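\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amssymb,stmaryrd,amsmath,amsthm,enumerate,hyperref}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ur}{ur}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\T}{\mathcal{T}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
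\newtheorem{remark}[theorem]{Remark}

\title{Components of Emerton-Gee stacks for split reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Emerton and Gee showed that the moduli stack of $n$-dimensional mod $p$ representations of the Galois group of a $p$-adic field $K$ is equidimensional, with components labelled by Serre weights. We treat all split reductive groups in good characteristic, including the exceptional groups, by counting representations along the optimal filtration of wild inertia. For $K\ne\mathbb{Q}_2$, we determine the dimension of the stack and its top-dimensional components, which proves the topological Breuil-M\'ezard conjecture in this setting. For $K\ne\Qp$, we also prove equidimensionality. The appendices contain a sharper estimate over $\Qp$ and the requisite families of extensions.
\end{abstract}

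\section{Introduction}

Let $K$ be an extension of $\Qp$ of finite degree $d$, with residue field $k$ and absolute Galois group $G_K$. The representations $G_K\to\GL_n(\Fb)$ are the points of an algebraic stack. Emerton and Gee \cite{EG} constructed this stack, showed that it is equidimensional of dimension $dn(n-1)/2$, and labelled its irreducible components by Serre weights, that is, by the irreducible mod $p$ representations of $\GL_n(k)$. Their description underlies the geometric form of the Breuil-M\'ezard conjecture.

Let $G$ be a split connected reductive group with $N$ positive roots. Lin \cite{Lin23a,Lin23b} constructed the analogous reduced stack $\X$ of representations $G_K\to G(\Fb)$ (see also \cite{Min}). One expects $\X$ to have dimension $dN$, and its top-dimensional components to correspond to Serre weights of the dual group, with a correction when the centre of $G$ is disconnected. Following \cite{Lin25}, we call this the \textit{topological Breuil-M\'ezard conjecture}. One also expects $\X$ to be equidimensional. Beyond $\GL_n$, the components were described by Lee for $\GSp_4$ \cite{Lee}, and Lin has treated classical groups \cite{Lin25}. For $G_2$, Lin has studied the related problem of crystalline lifts \cite{Lin20}. These works build representations by extension along particular parabolic subgroups with abelian or nearly abelian unipotent radicals. To our knowledge, not even the dimension of $\X$ has been determined in types $E_6$, $E_7$ and $E_8$.

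In this paper, we give an argument that is uniform in $G$. We assume only that $p$ is good for $G$. This is no condition in type $A$. It means $p\ge3$ in types $B$, $C$, $D$, it means $p\ge5$ in types $G_2$, $F_4$, $E_6$, $E_7$, and it means $p\ge7$ in type $E_8$. Section \ref{section_stacks} collects the facts about $\X$ that we need, and explains how to read off its components from the number of homomorphisms $G_K\to G(\F_q)$.

Wild inertia maps onto a finite $p$-subgroup of $G$. In Section \ref{section_optimal}, we attach to this subgroup its optimal cocharacter in the sense of Kempf, and thereby a canonical filtration of $G$. In Section \ref{section_mass}, we count the representations with a given filtration. Optimality confines the obstructions to a single abelian layer, and the finiteness of the number of nilpotent orbits controls what is left. The result is Theorem \ref{thm_mass}. When $K=\Qp$, we need to improve it by one, which we do in Appendix \ref{appendix_qp}.

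Only the principal filtration contributes to the main term, which we compute in Section \ref{section_top}. For $K\ne\mathbb{Q}_2$, Theorem \ref{thm_top} states that $\dim\X=dN$ and lists the components of this dimension. If $G$ has connected centre, then Corollary \ref{cor_serre} matches them with Serre weights. In Section \ref{section_equi}, we prove that there are no other components when $K\ne\Qp$ (Theorem \ref{thm_equi}). For example, if $G=E_8$, $p\ge7$ and $K\ne\Qp$, then $\X$ has exactly $|k|^8$ irreducible components, each of dimension $120d$. Our method does not exclude components of smaller dimension when $K=\Qp$, and we do not treat bad primes or non-split groups.

Let us separate what is borrowed from what is new. Optimal filtrations are due to Kempf \cite{Kem} and Hesselink \cite{Hes}, the passage to leading terms goes back to Kirwan \cite{Kir} and Ness \cite{Nes}, and the resulting strata have been used to count points of nullcones \cite{CP}. The tangent space argument in Lemma \ref{lemma_modality} is modelled on Richardson's \cite{Ric}. Emerton and Gee deduced equidimensionality from crystalline lifts \cite{EG}, and B\"ockle, Iyengar and Pa\v{s}k\=unas produced lifts by bounding the special fibre of a deformation ring \cite{BIP}. Our contributions are the stratification of Galois representations by the instability of wild inertia, the estimates for its strata, and the use of the optimal parabolic at a well-chosen point of each component. Together, these remove any need to analyse unipotent radicals case by case.

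\section{Emerton-Gee stacks}\label{section_stacks}

Throughout, $G$ is a split connected reductive group over $\mathbb{Z}_p$, and $p$ is good for $G$. Fix a split maximal torus $T$ of rank $r$ in a Borel subgroup $B$, with simple roots $\Delta$. We use the same letters for special fibres, and we take varieties over $\Fb$ unless stated otherwise. Galois representations are always continuous. Let $\varepsilon$ be the cyclotomic character, with Hodge-Tate weight $1$, and let $\omega$ be its reduction.

The group $G_K$ is topologically finitely generated. For a finite-dimensional $\F_q[G_K]$-module $V$, with $q$ a power of $p$, local duality and the Euler characteristic formula \cite[Chapter~VII]{NSW} give
\begin{align}\label{tate}
H^2(G_K,V)^*\cong H^0(G_K,V^*\otimes\omega),\qquad \dim Z^1(G_K,V)=(d+1)\dim V+h^2(V),
\end{align}
where $h^2(V)=\dim H^2(G_K,V)$.

Let $\X_G$ be the Emerton-Gee stack of \'etale $(\varphi,\Gamma)$-modules with $G$-structure, and let $\X$ be its underlying reduced stack. Components of $\X$ always mean irreducible components of $\X_{\Fb}$. We use the following three results.
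\begin{enumerate}[(a)]
\item The stack $\X$ is algebraic and of finite type over $\F_p$, with affine stabilisers. For a finite local $\F_p$-algebra $A$, the groupoid $\X_G(A)$ is that of representations $G_K\to G(A)$ \cite{Lin23a}.
\item If $\rho:G_K\to G(\Fb)$ has a crystalline lift with regular Hodge-Tate weights, then $\rho$ lies on an irreducible closed substack of $\X_{\Fb}$ of dimension $dN$. Indeed, it lies on the special fibre of a crystalline stack, which is equidimensional of that dimension \cite{Lin23b} (cf. \cite[Chapter~4]{EG}).
\item Let $L$ be a split connected reductive group. If $\rho:G_K\to L(\Fb)$ lands in no proper parabolic subgroup, then $\rho$ has a crystalline lift with regular Hodge-Tate weights \cite{Lin22}.
\end{enumerate}
We need (b) and (c) only in Section \ref{section_equi}.

\begin{definition}
Let $\Sigma$ be a conjugation-invariant set of representations $G_K\to G(\Fb)$. Its \textit{mass} over $\F_q$ is the number of $\rho\in\Sigma$ with values in $G(\F_q)$, divided by $|G(\F_q)|$.
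\end{definition}

In all asymptotic statements, $q$ tends to infinity through the powers of a sufficiently divisible power of $p$, while $G$ and $K$ are fixed. Suppose that $\Sigma$ is the set of points of a nonempty constructible subset of $\X_{\Fb}$, with dimension $e$ and with $c$ irreducible components of that dimension. By (a), its mass is the groupoid cardinality of its $\F_q$-points. Stratifying by quotient stacks and applying the Lang-Weil estimate, we see that
\begin{align}\label{lang_weil}
\text{the mass of $\Sigma$ is }(c+o(1))q^e.
\end{align}

\section{Optimal filtrations}\label{section_optimal}

It is convenient to replace the Lie algebra of $G$ by a better one. Let $\tilde{G}$ be the product, over the simple factors of the adjoint group $G_{\mathrm{ad}}$, of $\GL_{n+1}$ for a factor of type $A_n$ and of the simply connected cover for any other factor. Put $\g=\Lie\tilde{G}$. The groups $G$ and $\tilde{G}$ have the same root subgroups and flag varieties, and $G$ acts on $\g$ through $G_{\mathrm{ad}}$. Since $p$ is good, $\g$ has the following properties \cite{Jan}, \cite[Theorem~1.2]{BMRT}.
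\begin{itemize}
\item It carries a nondegenerate invariant symmetric bilinear form.
\item It has finitely many nilpotent orbits, and the tangent space to the orbit of $\xi$ is $[\g,\xi]$.
\item The centraliser in $\g$ of any subspace is the Lie algebra of its reduced centraliser in $\tilde{G}$.
\end{itemize}

Let $\lambda$ be a rational cocharacter of $G_{\mathrm{ad}}$. It defines a grading $\g=\bigoplus_{j\in\mathbb{Q}}\g_j$ by \textit{weight}, and a parabolic subgroup $P\subseteq G$ with Levi subgroup $L$ and unipotent radical $U$. We write $\g_{(0,1)}=\bigoplus_{0<j<1}\g_j$, and similarly for other intervals. For $j>0$, the root subgroups of weight at least $j$ generate a normal subgroup $U_{\ge j}$ of $P$ with Lie algebra $\g_{\ge j}$, and $U_{\ge j}/U_{>j}\cong\g_j$ as $L$-modules. Put
$$u(\lambda)=\dim\g_{\ge1},\qquad s(\lambda)=\dim\g_{(0,1)},\qquad n(\lambda)=\text{the number of positive roots of }L,$$
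so that $N=u(\lambda)+s(\lambda)+n(\lambda)$.

Fix a Euclidean norm on rational cocharacters that is invariant under conjugation. Let $\Pi$ be a finite $p$-subgroup of $G(\Fb)$. We say that $\lambda$ is \textit{optimal for $\Pi$} if it has minimal norm subject to $\Pi\subseteq U_{\ge1}$. By \cite{Kem,Hes}, optimal cocharacters exist, they all define the same $P$ and the same $U_{\ge j}$, they are conjugate under $P$, and each maximal torus of $P$ carries one. In particular, $P$ contains the normaliser of $\Pi$. The same holds for a subspace of the Lie algebra of a maximal unipotent subgroup, with $\g_{\ge1}$ in place of $U_{\ge1}$.

The \textit{type} of $\Pi$ is the dominant conjugate of its optimal cocharacters. There are finitely many types, as each is the shortest vector satisfying $\beta(\lambda)\ge1$ for $\beta$ in some set of roots.

\begin{lemma}\label{lemma_surjective}
Let $\lambda$ be optimal for $\Pi$, and let $W\subseteq\g_1$ be the span of the image of $\Pi$ in $U_{\ge1}/U_{>1}$. Let $j>0$. Then no nonzero element of $\g_{-j}$ commutes with $W$, and $[W,\g_{j-1}]=\g_j$.
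\end{lemma}
\begin{proof}
We first show that $\lambda$ is optimal for $W$. Since $\lambda$ normalises $W$, it lies in the optimal parabolic of $W$. So there is a maximal torus carrying both $\lambda$ and an optimal cocharacter $\mu$ for $W$. Write each element of $\Pi$ as a product of root elements for this torus. Every root that occurs either has $\lambda$-weight greater than $1$, or has $\lambda$-weight $1$ and $\mu$-weight at least $1$. Hence, for small rational $\epsilon>0$, it has weight at least $1$ for $(1-\epsilon)\lambda+\epsilon\mu$. If $\mu$ were shorter than $\lambda$, then this would contradict the optimality of $\lambda$ for $\Pi$.

It follows that the centraliser of $W$ in $\tilde{G}$ lies in the parabolic of $\lambda$. Therefore, the centraliser of $W$ in $\g$ lies in $\g_{\ge0}$. This is the first claim. The second is its transpose under the invariant form.
\end{proof}

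Let $\delta$ be the cocharacter with $\alpha(\delta)=1$ for every $\alpha\in\Delta$. For $\alpha\in\Delta$, let $U^\alpha$ be the unipotent radical of the minimal parabolic attached to $\alpha$. By the Bruhat decomposition, the intersection of $B$ with any other Borel subgroup is $B$-conjugate to a subgroup of some $T\ltimes U^\alpha$.

\begin{lemma}\label{lemma_simple}
Every type $\lambda$ satisfies $\alpha(\lambda)\le1$ for all $\alpha\in\Delta$. In particular, if $s(\lambda)=n(\lambda)=0$, then $\lambda=\delta$. Moreover, $\delta$ is optimal for a finite $p$-subgroup $\Pi\subseteq B$ if and only if $\Pi$ lies in no $U^\alpha$.
\end{lemma}
\begin{proof}
Suppose that $\lambda$ is dominant and optimal for $\Pi$, and that $\alpha(\lambda)>0$. Subtracting a small positive multiple of the fundamental coweight of $\alpha$ shortens $\lambda$. If $\alpha(\lambda)>1$, or if $\lambda=\delta$ and $\Pi\subseteq U^\alpha$, then this preserves the condition $\Pi\subseteq U_{\ge1}$. So neither case occurs.

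Conversely, suppose that $\Pi$ lies in no $U^\alpha$. Then $B$ is the only Borel subgroup containing $\Pi$. Hence, the optimal parabolic is $B$, and every simple root has weight at least $1$. By the first claim, the type is $\delta$.
\end{proof}

\section{Mass estimate}\label{section_mass}

For a representation $\rho:G_K\to G(\F_q)$, let $\Pi$ be the image of wild inertia. The \textit{type of $\rho$} is the type of $\Pi$. We write $M_\lambda(q)$ for the mass of the set of representations of type $\lambda$.

The optimal filtration is canonical. So it is defined over $\F_q$, and its parabolic contains $\rho(G_K)$. Therefore,
\begin{align}\label{mass_parabolic}
M_\lambda(q)=\frac{|\{\rho:G_K\to P(\F_q):\ \lambda\text{ is optimal for }\Pi\}|}{|P(\F_q)|},
\end{align}
where $P$ is the standard parabolic of $\lambda$. Put $Q=P/U_{\ge1}$ and $E=\g_{\ge1}/\g_{\ge2}$. Then $E$ is a $Q$-module, and every $\rho$ in (\ref{mass_parabolic}) lifts a tamely ramified homomorphism $\rho_0:G_K\to Q(\F_q)$.

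\begin{lemma}\label{lemma_lifts}
Let $\rho_0:G_K\to Q(\F_q)$ be tamely ramified, and let $G_K$ act on $E$ through $\rho_0$. The number of lifts $\rho:G_K\to P(\F_q)$ for which $\lambda$ is optimal is $O(q^{(d+1)u(\lambda)+h^2(E)})$, uniformly in $\rho_0$.
\end{lemma}
\begin{proof}
Fix $m$ topological generators of $G_K$, and lift their images to $P(\F_q)$. For every $\F_q$-algebra $A$, the group $U_{\ge1}(A)$ is nilpotent of bounded class and exponent. So all lifts of $\rho_0$ to $P(A)$ factor through one finite quotient of $G_K$. They therefore form a closed subscheme $\mathcal{Z}$ of the affine space $(U_{\ge1})^m$, defined by word equations.

Give each root coordinate the weight of its root. Multiplication, inversion and conjugation by $P(\F_q)$ express a coordinate of weight $j$ as a polynomial of weighted degree at most $j$. Hence, the equations of $\mathcal{Z}$ have bounded degree. By B\'ezout's theorem, the sum of the degrees of its irreducible components is bounded. So the number of $\F_q$-points at which the tangent space has dimension $e$ is $O(q^e)$.

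The tangent space at $\rho$ is $Z^1(G_K,\g_{\ge1})$. By (\ref{tate}), it remains to show that $h^2(\g_{\ge1})=h^2(E)$ when $\lambda$ is optimal. For $g\in\Pi$ with image $w\in W$, the operator $\Ad(g)-1$ raises weights by at least $1$, with leading term $[w,-]$. By Lemma \ref{lemma_surjective} and descending induction on weight, the images of $\g_{\ge1}$ under these operators span $\g_{\ge2}$. Since $\omega$ is tame, every element of $H^0(G_K,\g_{\ge1}^*\otimes\omega)$ is fixed by $\Pi$, and thus factors through $E$. Now apply (\ref{tate}) again.
\end{proof}

We identify $E^*$ with $\g_{(-2,-1]}$ by the invariant form, and we write $\pr:\g\to\g_{(-2,-1]}$ for the projection. An element $\eta\in\g_{\ge0}$ then acts on $E^*$ by $\xi\mapsto\pr[\eta,\xi]$.

The \textit{modality} of an action of an algebraic group is the maximum, over irreducible locally closed subvarieties $Z$ stable under the identity component, of $\dim Z$ minus the dimension of a general orbit in $Z$. Fix generators $\sigma$ and $\mathrm{Fr}$ of the tame quotient of $G_K$, with $\sigma$ generating tame inertia and $\mathrm{Fr}\,\sigma\,\mathrm{Fr}^{-1}=\sigma^{|k|}$. For $\tau\in T$, let $Q_\tau$ be its centraliser in $Q$, and let
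$$E^*_\tau=\{\xi\in E^*:\omega(\sigma)\tau\xi=\xi\}.$$
Let $m_\tau(\lambda)$ be the modality of $Q_\tau$ on $E_\tau^*$, and let $m(\lambda)=\max_\tau m_\tau(\lambda)$.

\begin{lemma}\label{lemma_modality}
We have $m_\tau(\lambda)\le\dim\g_{(0,1)}^\tau\le s(\lambda)$.
\end{lemma}
\begin{proof}
Let $Z\subseteq E_\tau^*$ be irreducible and stable under $Q_\tau^\circ$. It consists of nilpotent elements of $\g$, so a dense open subset lies in a single $\tilde{G}$-orbit. At a general $\xi\in Z$, every tangent vector to $Z$ is therefore of the form $[\eta,\xi]$. Taking eigencomponents, we may assume that $\tau$ fixes $\eta$.

If $|j|\ge1$, then $\pr[\g_j,\xi]=0$. Hence,
$$[\eta,\xi]=\pr[\eta,\xi]=\pr[\eta_{[0,1)},\xi]+\pr[\eta_{(-1,0)},\xi].$$
The first term is tangent to the orbit $Q_\tau\xi$. The second lies in a fixed space of dimension at most $\dim\g^\tau_{(-1,0)}=\dim\g^\tau_{(0,1)}$.
\end{proof}

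\begin{theorem}\label{thm_mass}
For every type $\lambda$, we have
$$M_\lambda(q)=O\left(q^{du(\lambda)+m(\lambda)}\right)\qquad\text{and}\qquad m(\lambda)\le s(\lambda).$$
\end{theorem}
\begin{proof}
A tame $\rho_0$ is determined by $\tau=\rho_0(\sigma)$ and $\phi=\rho_0(\mathrm{Fr})$. The element $\tau$ has order prime to $p$ and is conjugate to $\tau^{|k|}$. Looking at its eigenvalues in a faithful representation of $Q$, we find that $\tau^{e}=1$ for some $e$ that is prime to $p$ and independent of $q$ and $\rho_0$. Consider the variety
$$\mathcal{V}=\{(\tau,\phi,\xi)\in Q\times Q\times E^*:\ \tau^e=1,\ \ \phi\tau\phi^{-1}=\tau^{|k|},\ \ \omega(\sigma)\tau\xi=\xi=\omega(\mathrm{Fr})\phi\xi\}.$$
By (\ref{tate}), we have $\sum_{\rho_0}q^{h^2(E)}\le|\mathcal{V}(\F_q)|$.

The possible $\tau$ form finitely many conjugacy classes in $Q$, each of which meets $T$. Given $\tau\in T$ and $\xi\in E^*_\tau$, the possible $\phi$ form either the empty set or a coset of the stabiliser of $\xi$ in $Q_\tau$. So the fibre of $\mathcal{V}$ over $\tau$ has dimension at most $\dim Q_\tau+m_\tau(\lambda)$. Hence, $\dim\mathcal{V}\le\dim Q+m(\lambda)$.

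As $\dim P=\dim Q+u(\lambda)$, the first claim follows from (\ref{mass_parabolic}) and Lemma \ref{lemma_lifts}. The second is Lemma \ref{lemma_modality}.
\end{proof}

\begin{corollary}\label{cor_negligible}
Suppose that $K\ne\mathbb{Q}_2$. Then $M_\lambda(q)=O(q^{dN-1})$ for every type $\lambda\ne\delta$.
\end{corollary}
\begin{proof}
We have
$$du(\lambda)+m(\lambda)=dN-dn(\lambda)-(d-1)s(\lambda)-(s(\lambda)-m(\lambda)).$$
By Lemma \ref{lemma_simple}, one of $n(\lambda)$ and $s(\lambda)$ is positive. So the right-hand side is less than $dN$, except possibly when $d=1$, $n(\lambda)=0$ and $s(\lambda)>0$. In that case, $m(\lambda)<s(\lambda)$ by Proposition \ref{prop_qp}.
\end{proof}

\section{Top-dimensional components}\label{section_top}

By local class field theory and the choice of a uniformiser, the characters $t:G_K\to T(\Fb)$ are the points of the variety $\Hom(k^\times,T)\times T$. Put $I(t)=\{\alpha\in\Delta:\alpha\circ t=\omega\}$.

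\begin{definition}
A \textit{label} is a pair $(I,\T)$, where $I\subseteq\Delta$ and $\T$ is a connected component of the reduced variety $\{t:I\subseteq I(t)\}$.
\end{definition}

Each $\T$ is a translate of a torus of dimension $r-|I|$. A root $\beta$ outside the span of $I$ is nonconstant on $\T$, so $\beta\circ t\ne\omega$ for general $t\in\T$.

A representation $\rho:G_K\to B(\Fb)$ with diagonal character $t$ gives a class $c_\alpha\in H^1(G_K,\alpha\circ t)$ for each $\alpha\in\Delta$. We call $\rho$ \textit{maximally nonsplit} if every $c_\alpha$ is nonzero. Equivalently, $\rho$ cannot be conjugated by $B$ into any $T\ltimes U^\alpha$, so that $B$ is the only Borel subgroup containing its image. Let $\Sigma(I,\T)$ be the set of conjugates of maximally nonsplit representations with $t\in\T$ and $I(t)=I$. These sets are pairwise disjoint.

We call $\rho$ \textit{principal} if every $c_\alpha$ is nonzero on wild inertia. By Lemma \ref{lemma_simple}, this means that $\delta$ is optimal for $\Pi$. For the next proof, we grade $\g$ by $\delta$.

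\begin{proposition}\label{prop_principal}
Let $(I,\T)$ be a label, and let $t\in\T(\F_q)$ satisfy $\beta\circ t\ne\omega$ for every root $\beta$ outside the span of $I$. The number of principal representations $G_K\to B(\F_q)$ lifting $t$ is $(1+o(1))q^{(d+1)N+|I|}$, uniformly in $t$.
\end{proposition}
\begin{proof}
Lifts of $t$ to $B/U_{\ge2}$ are the elements of $Z^1(G_K,\g_1)$. By (\ref{tate}), there are $q^{(d+1)|\Delta|+|I|}$ of them. Such a lift extends to $B/U_{\ge3}$ if and only if $c_\alpha\cup c_\beta=0$ for each pair of adjacent simple roots. The group $H^2(G_K,(\alpha+\beta)\circ t)$ vanishes unless $\alpha,\beta\in I$ and $\omega=1$. In that case, the cup product is the perfect pairing on the $(d+2)$-dimensional space $H^1(G_K,\F_q)$.

Order $\Delta$ so that each root has at most one earlier neighbour, and choose the $c_\alpha$ in turn. Each of the $h^2(\g_2)$ conditions then confines one class to a hyperplane. The classes that vanish on wild inertia are unramified. They form a proper subspace of $H^1(G_K,\alpha\circ t)$, and also meet any such hyperplane in a proper subspace, since its dimension is $d+1\ge2$. Hence, the number of principal lifts to $B/U_{\ge2}$ that extend to $B/U_{\ge3}$ is
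\begin{align}\label{first_layer}
(1+o(1))q^{(d+1)\dim\g_1+|I|-h^2(\g_2)}.
\end{align}

Now let $j\ge2$, and take a principal lift to $B/U_{\ge j}$ that extends to $B/U_{\ge j+1}$. Its extensions form a torsor under $Z^1(G_K,\g_j)$. The group $U_{\ge j}/U_{\ge j+2}\cong\g_{\ge j}/\g_{\ge j+2}$ is abelian. So the obstruction to extending one step further is an affine function on this torsor, whose linear part is the connecting map
$$Z^1(G_K,\g_j)\to H^2(G_K,\g_{j+1}).$$
By Lemma \ref{lemma_surjective}, a $\Pi$-invariant functional on $\g_{\ge j}/\g_{\ge j+2}$ vanishes on $\g_{j+1}$. By duality, $H^2(G_K,\g_{j+1})$ maps to zero in $H^2(G_K,\g_{\ge j}/\g_{\ge j+2})$, so the connecting map is surjective. Therefore, exactly
\begin{align}\label{later_layers}
q^{(d+1)\dim\g_j+h^2(\g_j)-h^2(\g_{j+1})}
\end{align}
of the extensions continue to $B/U_{\ge j+2}$. The product of (\ref{first_layer}) with (\ref{later_layers}) over all $j\ge2$ telescopes to the stated value.
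\end{proof}

\begin{theorem}\label{thm_top}
Let $G$ be a split connected reductive group for which $p$ is good, and let $K\ne\mathbb{Q}_2$. Then $\dim\X=dN$. For each label $(I,\T)$, the closure of $\Sigma(I,\T)$ contains exactly one irreducible component of $\X$ of dimension $dN$. This gives a bijection from the set of labels to the set of top-dimensional components of $\X$.
\end{theorem}
\begin{proof}
Fix a label. There are $(1+o(1))q^{r-|I|}$ characters $t$ as in Proposition \ref{prop_principal}. Only $O(q^{r-|I|-1})$ other $t\in\T(\F_q)$ satisfy $I(t)=I$, and each has $O(q^{(d+1)N+|I|})$ principal lifts by Lemma \ref{lemma_lifts}. Dividing by $|B(\F_q)|=(1+o(1))q^{r+N}$, we see that the representations of type $\delta$ in $\Sigma(I,\T)$ have mass $(1+o(1))q^{dN}$.

Every representation of type $\delta$ lies in some $\Sigma(I,\T)$. By Corollary \ref{cor_negligible}, it follows that each $\Sigma(I,\T)$ has mass $(1+o(1))q^{dN}$, and that the complement of their union has mass $O(q^{dN-1})$.

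By Proposition \ref{prop_families} and Chevalley's theorem, the conjugates of $B$-valued representations with $t\in\T$ and $I(t)=I$ form a constructible subset of $\X_{\Fb}$. So do the conjugates of representations valued in $T\ltimes U^\alpha$. Removing the latter sets from the former leaves $\Sigma(I,\T)$, which is thus constructible.

By (\ref{lang_weil}), each $\Sigma(I,\T)$ has dimension $dN$, with one component of that dimension, while the complement of their union has smaller dimension. Finally, disjoint constructible sets cannot be dense in the same irreducible component.
\end{proof}

Let $G^\vee$ be the split dual group over $k$. A \textit{Serre weight} is an isomorphism class of irreducible $\Fb$-representations of $G^\vee(k)$.

\begin{corollary}\label{cor_serre}
In Theorem \ref{thm_top}, suppose that $G$ has connected centre, and choose a cocharacter $\eta$ of $T$ lifting $\delta$. Then the top-dimensional components of $\X$ are in bijection with the Serre weights. There are $|k|^{|\Delta|}(|k|-1)^{r-|\Delta|}$ of them.
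\end{corollary}
\begin{proof}
By \cite{Cur}, Serre weights are parametrised by pairs $(\chi,I)$, where $\chi$ is a character of $T^\vee(k)$ and $I$ is a set of simple roots whose coroots in $G^\vee$ are killed by $\chi$. Equivalently, $\chi\in\Hom(k^\times,T)$ and $\alpha\circ\chi=1$ for all $\alpha\in I$.

As the centre is connected, $\Delta$ is part of a basis of the character lattice of $T$. Hence, the $t$ with $I\subseteq I(t)$ and $t|_{k^\times}=\chi\cdot(\eta\circ\omega)|_{k^\times}$ form a single component $\T$, and every label arises once in this way. The number of pairs is $\sum_{I\subseteq\Delta}(|k|-1)^{r-|I|}$.
\end{proof}

\begin{example}\label{example_exceptional}
For the adjoint exceptional groups and any $K$, we obtain the following table.
\begin{center}
\begin{tabular}{c|ccccc}
$G$ & $G_2$ & $F_4$ & $E_6$ & $E_7$ & $E_8$\\ \hline
good primes & $p\ge5$ & $p\ge5$ & $p\ge5$ & $p\ge5$ & $p\ge7$\\
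$\dim\X$ & $6d$ & $24d$ & $36d$ & $63d$ & $120d$\\
top-dimensional components & $|k|^2$ & $|k|^4$ & $|k|^6$ & $|k|^7$ & $|k|^8$
\end{tabular}
\end{center}
\end{example}

\section{Equidimensionality}\label{section_equi}

To show that a component has dimension $dN$, it suffices to lift one of its general points. We look for the lift inside a parabolic that refines the optimal one, and so we need to know how far this parabolic can move.

Let $\lambda$ be optimal for $\Pi$. Let $P'\subseteq P$ be a parabolic subgroup of $G$ with unipotent radical $U'$, and put $n'=\dim(U'\cap L)$. Thus, $\dim U'=u(\lambda)+s(\lambda)+n'$. Consider the closed subvariety
$$\mathcal{F}=\{gP'\in G/P':g^{-1}\Pi g\subseteq U'\}.$$

\begin{lemma}\label{lemma_flags}
The dimension of $\mathcal{F}$ at the point $P'$ is at most $s(\lambda)+2n'$.
\end{lemma}
\begin{proof}
We may compute in $\tilde{G}$. Let $\mathfrak{p}'$ and $\mathfrak{u}'$ be the Lie algebras of the corresponding subgroups. A tangent vector to $\mathcal{F}$ is a class $\eta\in\g/\mathfrak{p}'$ with $(\Ad(g)-1)\eta\in\mathfrak{u}'$ for all $g\in\Pi$.

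If the lowest component of $\eta$ had weight less than $-1$, then it would commute with $W$, contrary to Lemma \ref{lemma_surjective}. So $\eta\in\g_{\ge-1}/\mathfrak{p}'$. Looking at weight $0$, we get $[W,\eta_{-1}]\subseteq\mathfrak{u}'\cap\g_0$. This says that $\eta_{-1}$ is orthogonal to $[W,\mathfrak{p}'\cap\g_0]$. Since $[W,\g_0]=\g_1$, the latter subspace has codimension at most $n'$ in $\g_1$. So $\eta_{-1}$ lies in a space of dimension at most $n'$. The other components lie in $\g_{>-1}/\mathfrak{p}'$, which has dimension $s(\lambda)+n'$.
\end{proof}

\begin{theorem}\label{thm_equi}
Let $G$ be a split connected reductive group for which $p$ is good, and let $K\ne\Qp$. Then $\X$ is equidimensional of dimension $dN$. In particular, Theorem \ref{thm_top} and Corollary \ref{cor_serre} describe all of its irreducible components.
\end{theorem}
\begin{proof}
Let $\mathcal{C}$ be a component, and let $\mathcal{C}^\circ$ be the set of its points that lie on no other component. Compare (\ref{lang_weil}) for $\mathcal{C}^\circ$ with Theorem \ref{thm_mass} for the finitely many types that occur in $\mathcal{C}^\circ$. We find a point $\rho\in\mathcal{C}^\circ$ whose type $\lambda$ satisfies
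\begin{align}\label{component_bound}
\dim\mathcal{C}\le du(\lambda)+s(\lambda).
\end{align}
By (b) of Section \ref{section_stacks}, it suffices to give $\rho$ a crystalline lift with regular Hodge-Tate weights.

After conjugation, $\lambda$ is optimal for $\Pi$, and $\rho$ lands in a standard parabolic $P'=L'\ltimes U'\subseteq P$ such that the projection $\rho'$ to $L'$ lands in no proper parabolic of $L'$. Note that $\rho'$ is tame. Let $Z$ be the maximal central torus of $L'$, and put $z=\dim Z$. By (c), there is a crystalline lift $\tilde{\rho}':G_K\to L'(\mathcal{O})$ with regular weights, where $\mathcal{O}$ is the ring of integers of a sufficiently large finite extension of $\Qp$. Let $\varpi$ be a uniformiser and $\F$ the residue field.

Choose a cocharacter $\nu$ of $Z$ that is positive on the roots of $U'$, and twist $\tilde{\rho}'$ by a large positive power of $\nu\circ\varepsilon^{p-1}$. Then every $P'$-valued representation whose projection to $L'$ is an unramified central twist of $\tilde{\rho}'$ is crystalline, with weights that are regular for $G$. To see this, filter a faithful representation of $G$ by $\nu$-weight. Then use the fact that an extension of crystalline representations is crystalline whenever, at each embedding, every weight of the subobject exceeds every weight of the quotient by at least $2$ (see \cite[\S.~6.3]{EG}).

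Let $\Lambda$ be the completed local ring of $Z_{\mathcal{O}}$ at the identity of its special fibre, and let $\ur:G_K\to Z(\Lambda)$ be the universal unramified character. Let $R$ be the complete local $\Lambda$-algebra classifying $P'$-valued lifts of $\rho$ whose projection to $L'$ equals $\tilde{\rho}'\cdot\ur$. Obstruction theory presents $R$ as a quotient of a power series ring over $\Lambda$ in $\dim Z^1(G_K,\Lie U')$ variables by $h^2(\Lie U')$ relations. By (\ref{tate}),
\begin{align}\label{lower_bound}
\dim R\ge1+z+(d+1)\dim U'.
\end{align}

Next, we bound $R/\varpi$. Apply Proposition \ref{prop_families} to $P'$ and the family of unramified twists of $\rho'$ over $Z_\F$. We obtain an algebraic stack $\Y$ of finite type, with a morphism $\Y_{\mathrm{red}}\to\X$ and a point $y$ above $\rho$. The deformations of $y$ are the points of $R/\varpi$ modulo conjugation by $U'$. Hence,
$$\dim R/\varpi-\dim U'=\dim_y\Y\le\dim\mathcal{C}+\dim_y\Y_\rho,$$
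where $\Y_\rho$ is the fibre of $\Y\to\X_G$ over $\rho$.

The completion of $\Y_\rho$ at $y$ classifies pairs $(gU',a)$, in the formal neighbourhood of $(U',1)$ in $G/U'\times Z$, such that $g^{-1}\rho g$ is $P'$-valued with projection $\rho'\cdot\ur_a$. Here, $\ur_a$ is the unramified character taking $\mathrm{Fr}$ to $a$. This projection is tame, so $(gU',a)\mapsto gP'$ maps the completion to that of the scheme defined by the equations of $\mathcal{F}$. The fibre over $P'$ classifies $(l,a)\in L'\times Z$ with $l^{-1}\rho'l=\rho'\cdot\ur_a$. Applying the characters of $L'$, we see that $a$ lies in a finite subgroup scheme. So this fibre has the dimension of the centraliser of $\rho'$ in $L'$. That dimension is $z$, because $\rho'$ lands in no proper parabolic \cite{Mar}.

By Lemma \ref{lemma_flags}, we get $\dim_y\Y_\rho\le z+s(\lambda)+2n'$. Together with (\ref{component_bound}) and the hypothesis $d\ge2$, this gives
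\begin{align}\label{upper_bound}
\dim R/\varpi\le z+\dim U'+du(\lambda)+2(s(\lambda)+n')\le z+(d+1)\dim U'.
\end{align}
By (\ref{lower_bound}) and (\ref{upper_bound}), $\varpi$ is not nilpotent in $R$. So $R$ has a $\overline{\mathbb{Z}}_p$-point, which is the required lift.
\end{proof}

\begin{remark}
We used $d\ge2$ only for the last inequality in (\ref{upper_bound}). When $K=\Qp$ and $p$ is odd, Theorem \ref{thm_top} accounts for every top-dimensional cycle on $\X$, but we have not shown that there are no smaller components.
\end{remark}

\appendix

\section{Mass estimate over $\Qp$}\label{appendix_qp}

Lemma \ref{lemma_modality} holds for any $\lambda$. Here, we use optimality to make it strict in the one case that Corollary \ref{cor_negligible} leaves over.

\begin{proposition}\label{prop_qp}
Let $K=\Qp$ with $p$ odd. Let $\lambda$ be a type with $n(\lambda)=0$ and $s(\lambda)>0$. Then $m(\lambda)<s(\lambda)$.
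\end{proposition}
\begin{proof}
Suppose that $m_\tau(\lambda)=s(\lambda)$. By Lemma \ref{lemma_modality}, $\tau$ acts trivially on $\g_{(0,1)}$, so that $Q_\tau=Q$. Let $J$ be the nonempty set of simple roots of weight less than $1$. By Lemma \ref{lemma_simple}, the other simple roots have weight $1$. Grade $\g=\bigoplus_i\g[i]$ by the sum of the coefficients of the simple roots outside $J$, and put $\m=\g[0]$. Then
$$\g_{(-1,1)}\subseteq\m\qquad\text{and}\qquad\g_1=\m_1\oplus\bigoplus_{\beta\in\Delta-J}\g_\beta,$$
where $\g_\beta$ is the root space of $\beta$. The spaces $\g_\beta$ in this sum commute with $\m_{<0}$. Applying Lemma \ref{lemma_surjective} to any $\Pi$ of type $\lambda$, we deduce that
\begin{align}\label{levi_optimal}
\text{no nonzero element of $\m_{<0}$ commutes with $\m_1$},\qquad\text{and}\qquad[\m_1,\g_{(-1,0)}]=\g_{(0,1)}.
\end{align}

The element $\tau$ acts trivially on $\m$, whereas $\omega(\sigma)\ne1$. So $E^*_\tau$ lies in $V=\g[-1]\cap\g_{>-2}$. All weights in $\g[-1]$ are at most $-1$. Hence, $\m_1$ kills $V$, and $Q$ acts on $V$ through the adjoint action of the Borel subgroup with Lie algebra $\m_{\ge0}$.

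Choose an irreducible $Q$-stable $Z\subseteq E^*_\tau$ that attains the modality. After shrinking, we may assume that $Z$ is smooth, lies in one $\tilde{G}$-orbit, and has $Q$-orbits of constant dimension. Let $\xi\in Z$. Then $T_\xi Z\subseteq[\g,\xi]\cap\g[-1]=[\m,\xi]$. Consider the linear map
$$\theta:\g_{(-1,0)}\to V/T_\xi(Q\xi),\qquad f\mapsto\pr[f,\xi].$$
If $\eta\in\m$ and $[\eta,\xi]\in V$, then the class of $[\eta,\xi]$ is $\theta(\eta_{(-1,0)})$. So the image of $\theta$ contains $T_\xi Z/T_\xi(Q\xi)$, which has dimension $s(\lambda)$. Therefore, $\theta$ is an isomorphism onto this space. We record three consequences, valid for all $\xi\in Z$.
\begin{enumerate}[(i)]
\item If $\eta\in\m$ and $[\eta,\xi]=0$, then $\eta_{(-1,0)}=0$.
\item For each $f\in\g_{(-1,0)}$, there is $\eta'\in\m_{\le-1}$ with $[f+\eta',\xi]\in T_\xi Z$.
\item For each nonzero $f\in\g_{(-1,0)}$, the vector $\pr[f,\xi]$ is a nonzero element of $T_\xi Z$.
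\end{enumerate}

Take $f$ and $\eta'$ as in (ii), and let $x\in\m_1$. Since $x$ kills both $\xi$ and $T_\xi Z$, the Jacobi identity gives
$$[[x,f+\eta'],\xi]=0.$$
By (i), we have $[x,\eta'_{(-2,-1)}]=0$ for all such $x$. So $\eta'_{(-2,-1)}=0$ by (\ref{levi_optimal}). Applying $\pr$ to the displayed equation, we get $[[x,f],\xi]+[[x,\eta'_{-1}],\xi]=0$. Here, $[x,\eta'_{-1}]$ lies in $\g_0$, which is the Lie algebra of a maximal torus. By (\ref{levi_optimal}) again, $[\g_{(0,1)},\xi]\subseteq[\g_0,\xi]$.

Fix $\alpha\in J$, with root vectors $e_{\pm\alpha}$. Let $S$ be the set of roots whose coordinates do not vanish identically on $Z$. Call $\gamma\in S$ \textit{lowest} if $\gamma-\alpha\notin S$. We claim that some $\xi'\in Z$ is supported on lowest roots.

Choose $\xi\in Z$ with support exactly $S$, and choose $h\in\g_0$ with $[e_\alpha,\xi]=[h,\xi]$. As $p$ is odd and good, every $\alpha$-string has at most $p$ elements, and the structure constants are nonzero. If $[e_\alpha,\xi]=0$, then every root in $S$ is lowest, and we take $\xi'=\xi$. Otherwise, comparing coefficients shows that $\gamma(h)=0$ for each lowest $\gamma$. Every root in $S$ has the form $\gamma+i\alpha$, with $\gamma$ lowest and $0\le i<p$, and its value on $h$ is $i\alpha(h)$. Since $[h,\xi]\ne0$, we have $\alpha(h)\ne0$. So some element $g$ of the root subgroup of $\alpha$ satisfies $\Ad(g)(h-e_\alpha)=h$. Then $\xi'=g\xi\in Z$ commutes with $h$, and is therefore supported on lowest roots. This proves the claim.

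Now $[e_{-\alpha},\xi']$ has no component in $S$, while $T_{\xi'}Z$ is supported on $S$. This contradicts (iii).
\end{proof}

\section{Families of extensions}\label{appendix_families}

The following is the usual construction of families of extensions from the Herr complex (cf. \cite[\S.~5.4]{EG}), carried out one central layer at a time.

Let $L'\ltimes U'$ be a standard parabolic of $G$, and let $H=L'\ltimes V$, where $V\subseteq U'$ is a normal subgroup of the parabolic generated by root subgroups. Let $\F$ be a finite field, and let $\rho':G_K\to L'(\F)$. The unramified twists of $\rho'$ by the maximal central torus $Z$ of $L'$ form a family of \'etale $(\varphi,\Gamma)$-modules with $L'$-structure over $Z_\F$ \cite[\S.~5.3]{EG}. Let $S$ be a locally closed subscheme of $Z_\F$. Let $\Y$ be the stack over $S$ of \'etale $(\varphi,\Gamma)$-modules with $H$-structure whose quotient with $L'$-structure is identified with this family. Extension of structure group gives a morphism $\Y\to\X_G$. Over a finite local $\F$-algebra, a point of $\Y$ above $a\in S$ is an $H$-valued Galois representation with projection $\rho'\cdot\ur_a$, up to conjugation by $V$.

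\begin{proposition}\label{prop_families}
The stack $\Y$ is algebraic and of finite type over $\F$.
\end{proposition}
\begin{proof}
Filter $V=V_1\supseteq V_2\supseteq\cdots$ by weight for a cocharacter of $Z$ that is positive on $U'$. Each $V_i/V_{i+1}$ is a linear representation of $L'$ and is central in $V/V_{i+1}$. Let $\Y_i$ be the stack attached to $H/V_i$, so that $\Y_1=S$. It suffices to show that each $\Y_{i+1}\to\Y_i$ is representable by algebraic stacks of finite type.

Take a point of $\Y_i$ over a finite type $\F$-algebra $A$. It gives a projective \'etale $(\varphi,\Gamma)$-module $M$, associated with $V_i/V_{i+1}$. The underlying torsor lives on an affine scheme, so it lifts to $H/V_{i+1}$, uniquely up to isomorphism. The actions of $\varphi$ and of a topological generator of $\Gamma\cong\mathbb{Z}_p$ lift as well, each up to an element of $M$. The failure of these lifts to commute is an element $o$ in degree $2$ of the Herr complex
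$$M\to M\oplus M\to M.$$
As for extensions of $(\varphi,\Gamma)$-modules, continuity of the $\Gamma$-action is automatic. Hence, the lifts of our point are the solutions of $\partial c=o$ in degree $1$, modulo elements of degree $0$.

By \cite[\S.~5.1]{EG}, the Herr complex is quasi-isomorphic to a complex $C^0\to C^1\to C^2$ of finitely generated projective $A$-modules, compatibly with finite type base change. So the fibre of $\Y_{i+1}\to\Y_i$ over $A$ is the quotient of an affine $A$-scheme $\{c\in C^1:\partial c=o\}$ by the vector group $C^0$.
\end{proof}

\end{document}
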